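\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[A Liouville theorem for type I superconductors]{A Liouville theorem for the Ginzburg-Landau equations of type I superconductors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, below the critical coupling, every finite energy solution of the magnetic Ginzburg-Landau equations in the plane is the vacuum or a rotationally symmetric vortex. Nothing is assumed about its degree, zeros, stability or minimality.
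\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the magnetic Ginzburg-Landau, or abelian Higgs, equations on $\R^2$. For $\phi:\R^2\to\mathbb{C}$ and $A:\R^2\to\R^2$, write $D_j=\partial_j-iA_j$ and $B=\partial_1A_2-\partial_2A_1$. Given a coupling constant $\lambda>0$, the energy is
\[
E(\phi,A)=\frac12\int_{\R^2}\Big(|D\phi|^2+B^2+\frac\lambda4(1-|\phi|^2)^2\Big)dx,
\]
and its critical points satisfy
\begin{equation}\label{eq:GL}
\begin{cases}
-(D_1^2+D_2^2)\phi=\frac\lambda2(1-|\phi|^2)\phi,\\[2pt]
(\partial_2B,-\partial_1B)=\im(\bar\phi D\phi).
\end{cases}
\end{equation}
The system is invariant under translations and under gauge transformations $(\phi,A)\mapsto(e^{i\xi}\phi,A+\nabla\xi)$. Weak solutions of finite energy are smooth in a suitable gauge \cite{JT}, so we work with smooth ones. The degree of such a solution is the winding number of $\phi$ on large circles.

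The \emph{vacuum} is the solution $(1,0)$. A \emph{symmetric vortex} of degree $N\in\mathbb{Z}\setminus\{0\}$ is a solution given in polar coordinates $(r,\vartheta)$ by
\begin{equation}\label{eq:ansatz}
\phi=f(r)e^{iN\vartheta},\qquad A=Na(r)\nabla\vartheta,
\end{equation}
where the real functions $f,a$ satisfy
\begin{equation}\label{eq:ode}
\begin{cases}
f''+\dfrac{f'}r=\Big(\dfrac{N^2(1-a)^2}{r^2}-\dfrac\lambda2(1-f^2)\Big)f,\qquad a''-\dfrac{a'}r=-f^2(1-a),\\[8pt]
f(0)=a(0)=0,\qquad f(\infty)=a(\infty)=1.
\end{cases}
\end{equation}

The range $0<\lambda<1$ describes superconductors of type I. Numerical and asymptotic studies indicate that in this range any two vortices attract each other, whatever their signs; see \cite{JR} and \cite[Chapter 7]{MS}. One therefore expects that no other static configuration exists. We prove that this is so. Put
\begin{equation}\label{eq:def}
s=1-|\phi|^2,\qquad u_1=\frac s2-B,\qquad u_2=\frac s2+B,\qquad \mu=\frac{1-\lambda}2.
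\end{equation}
Away from the zeros of $\phi$, these gauge invariant functions solve the closed system
\begin{equation}\label{eq:system}
-\Delta u_i=\frac{|\nabla u_i|^2}{1-s}+(1-s)(\mu s-u_i),\qquad s=u_1+u_2.
\end{equation}
We construct a monotone quantity for (\ref{eq:system}) and obtain the following rigidity.

\begin{thm}\label{thm:parallel}
Let $0<\lambda<1$ and let $(\phi,A)$ be a finite energy solution of (\ref{eq:GL}). At each point of $\R^2$ there is $\theta\in[0,1]$ with $\nabla u_1=\theta\nabla s$. Equivalently, $\nabla B$ and $\nabla s$ are parallel and $|\nabla B|\le\frac12|\nabla s|$.
\end{thm}

From it we deduce our main theorem.

\begin{thm}\label{thm:main}
Let $0<\lambda<1$. Up to a translation and a gauge transformation, every finite energy solution of (\ref{eq:GL}) is the vacuum or a symmetric vortex.
\end{thm}

Symmetric vortices of every degree were constructed by Plohr \cite{P} and Berger-Chen \cite{BC}. In a recent preprint, Murakami \cite[Theorem A]{Mu1} proved that (\ref{eq:ode}) has exactly one solution for each $|N|\ge1$ and $\lambda>0$. Gustafson-Sigal \cite[Theorem 1]{GS} proved that for $\lambda<1$ the corresponding vortex is linearly stable modulo the symmetries. With these results, which we use nowhere else, Theorem \ref{thm:main} gives a complete classification.

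\begin{cor}\label{cor:class}
For $0<\lambda<1$ and each $N\in\mathbb{Z}$, the system (\ref{eq:GL}) has exactly one finite energy solution of degree $N$, up to translations and gauge transformations. None of these solutions is linearly unstable.
\end{cor}

\begin{rem}
In Section \ref{sec:radial} we show directly that $f'>0$. Thus $\phi$ has at most one zero, and there are no static multi-vortex or vortex-antivortex configurations. The condition $\lambda<1$ cannot be dropped: non-symmetric solutions exist for $\lambda=1$ by Taubes \cite{T1}, and in the type II range $\lambda>1$ by Ting-Wei \cite{TW}.
\end{rem}

At the critical coupling $\lambda=1$, the finite energy solutions were classified in 1980. Taubes \cite{T2} showed that $u_1$ or $u_2$ vanishes identically, so that (\ref{eq:GL}) reduces to a first order system. Its solutions of degree $N$ are parametrized by $|N|$ arbitrary points of the plane \cite{T1}. See also the monograph of Jaffe-Taubes \cite{JT}. For $\lambda\ne1$ there is no such reduction, and the classification problem has remained open since then.

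The earlier results for $\lambda\ne1$ that we know of concern either symmetric solutions or minimizers. Besides those quoted above, Rivi\`ere \cite{R} proved that the symmetric vortex is the only minimizer of degree one when $\lambda$ is large, and Wei-Wu \cite{WW} treated minimizers for $\lambda>1$ close to $1$. Murakami \cite{Mu2} recently identified the minimizers of degree one for every $\lambda>0$, by rearranging $|\phi|$. A comparison of energies gives no information on other critical points. To our knowledge, Theorem \ref{thm:main} was not known for any $\lambda<1$ in any degree, including degree zero.

For the equation without a magnetic field, symmetry in degree one is due to Mironescu \cite{Mi}. The usual tool for symmetry of arbitrary solutions is the moving plane method \cite{GNN}, which extends to cooperative systems \cite{BS}. The system (\ref{eq:system}) is not cooperative, even along a symmetric vortex; see Remark \ref{rem:coop}.

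Another route to symmetry is to find a quantity that is monotone along level sets, and to show by a Pohozaev identity that it has the same value at both ends. It was used by Lions \cite{L} in the disc, by Chanillo-Kiessling \cite{CK1,CK2} for Liouville systems and for curl-free non-magnetic vortices, and by Fang-Ma-Wei \cite{FMW}, in the form of a monotone mass, for entire solutions of $\sigma_2$ equations. We follow this general scheme. In those works monotonicity comes from the isoperimetric inequality, whereas here it comes from a Bochner type inequality for torsion functions. The latter is related to the $P$-function argument of Weinberger \cite{W}. Torsion functions of level sets were used to prove symmetry of steady Euler flows by G\'omez-Serrano, Park, Shi and Yao \cite{GPSY}.

Let us describe the proof informally. The main new point is that we do not use the superlevel sets $\{s>t\}$ themselves. In $\{s>t\}$ we solve the double obstacle problem for the Laplacian with the constraint
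\[
t-u_2\le\eta\le u_1,
\]
and we work on its non-coincidence set. On this set $u_1-\eta$ and $u_2-(t-\eta)$ are both positive, and this gives the weight in the Bochner inequality its sign. The price is a free boundary inside $\{s>t\}$. However, $\eta$ can touch an obstacle there only where the corresponding $u_i$ is subharmonic, and at such points (\ref{eq:system}) is cooperative. The free boundary therefore contributes with the right sign. The resulting mass tends to zero as $t\to0$ by the Pohozaev identity, and is asymptotically nonnegative as $t\to1$. Since it is nonincreasing, its dissipation vanishes, which is Theorem \ref{thm:parallel}. All computations are carried out for a smooth penalized problem, so no regularity of level sets or of free boundaries is needed.

The paper is arranged as follows. Section \ref{sec:prelim} collects basic facts about solutions. Section \ref{sec:obstacle} introduces the penalized obstacle problem, and Section \ref{sec:local} proves the estimates needed to remove the penalization. The monotonicity formula is established in Section \ref{sec:mass}, and Section \ref{sec:asymp} evaluates the mass at its two ends. Theorems \ref{thm:parallel} and \ref{thm:main} are proved in Section \ref{sec:proof}. Section \ref{sec:radial} deals with the radial profiles, and the appendix contains the Pohozaev identity.

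\section{Preliminary discussion}\label{sec:prelim}

From now on $0<\lambda<1$, so that $\mu>0$, and $(\phi,A)$ is a smooth finite energy solution of (\ref{eq:GL}). We use the notation (\ref{eq:def}) and write $\rho=|\phi|^2=1-s$. The letter $C_0$ denotes positive constants that depend only on the solution. Apart from standard elliptic theory, the only result we need is the following.

\begin{thm}[{\cite[Chapter III]{JT}}]\label{thm:JT}
We have $|\phi|\le1$, and there is $c_0>0$ such that
\[
s+|B|+|D\phi|\le C_0e^{-c_0|x|}\quad\text{on }\R^2.
\]
\end{thm}

\begin{lem}\label{lem:analytic}
In any gauge with $\dv A=0$, the pair $(\phi,A)$ is real analytic. The functions $s$ and $B$ are real analytic, each of their derivatives is bounded on $\R^2$, and $\{\phi=0\}$ has measure zero.
\end{lem}

\begin{proof}
When $\dv A=0$, (\ref{eq:GL}) is a semilinear system with principal part $\Delta$ and polynomial nonlinearity, so its solutions are analytic. On any disc of radius $2$ we may use the gauge $A=(-\partial_2\xi,\partial_1\xi)$, where $\Delta\xi=B$ and $\xi=0$ on the boundary. Then $|A|\le C_0$ and $|\phi|\le1$, and interior estimates bound all derivatives on the concentric unit disc. Finally, $\rho$ is analytic and not identically zero.
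\end{proof}

The next computation is that of Taubes \cite{T2,JT}. Put
\[
g_1=|(D_1+iD_2)\phi|^2,\qquad g_2=|(D_1-iD_2)\phi|^2.
\]

\begin{lem}\label{lem:system}
On all of $\R^2$, for $i=1,2$,
\begin{equation}\label{eq:ui}
\Delta u_i=-g_i+\rho(u_i-\mu s),\qquad|\nabla u_i|^2=\rho g_i.
\end{equation}
Unless the solution is gauge equivalent to the vacuum, $u_1>0$ and $u_2>0$.
\end{lem}

\begin{proof}
From (\ref{eq:GL}) and $[D_1,D_2]=-iB$ we get
\[
\tfrac12\Delta s=-|D\phi|^2+\tfrac\lambda2\rho s,\qquad\Delta B=\rho B-2\im(\overline{D_1\phi}\,D_2\phi).
\]
Since $g_{1,2}=|D\phi|^2\mp2\im(\overline{D_1\phi}\,D_2\phi)$, the first identity follows. The second follows from
\[
\bar\phi(D_1+iD_2)\phi=-(\partial_1+i\partial_2)u_1,\qquad\bar\phi(D_1-iD_2)\phi=-(\partial_1-i\partial_2)u_2.
\]
If $s\equiv0$, then $D\phi\equiv0$ and we have the vacuum. Otherwise $(-\Delta+\rho)u_i=g_i+\mu\rho s$ is nonnegative and not identically zero. As $u_i\to0$ at infinity, the strong maximum principle gives $u_i>0$.
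\end{proof}

We exclude the vacuum from now on, so that $0<u_i<s\le1$. Define
\[
\Pi(y_1,y_2)=y_1y_2-\frac\mu2(y_1+y_2)^2.
\]
Then $\Pi(u_1,u_2)=\frac\lambda4s^2-B^2$, and the Pohozaev identity (Theorem \ref{thm:poho}) reads
\begin{equation}\label{eq:poho}
\int_{\R^2}\Pi(u_1,u_2)\,dx=0.
\end{equation}

\section{A double obstacle problem}\label{sec:obstacle}

In this section we set up a penalized double obstacle problem and describe its limit. Penalization is a standard device; see \cite{KS}. To avoid boundary terms we work on a large torus.

Fix $\tau\in(0,\frac18)$ and let $I=[\tau,1-\tau]$. By Theorem \ref{thm:JT} we may take $R=C_0\log(1/\tau)\ge1$ such that $s<\tau$ for $|x|\ge R$. Multiply $u_1$, $u_2$ and $s$ by $\zeta_0(x/R)$, where $0\le\zeta_0\le1$ is a fixed smooth function that equals $1$ for $|x|\le1$ and $0$ for $|x|\ge2$. Regard the products as functions on
\[
\T=\R^2/(6R\mathbb{Z})^2,
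\]
and keep their names. They are nonnegative, $s=u_1+u_2\le1$, and their $C^3$ norms are at most $C_0$. For $t\in I$ the set $\{s\ge t\}$ lies in $\{|x|<R\}$, where nothing has changed and (\ref{eq:ui}) holds.

Integrals without a domain are taken over $\T$ with respect to $x$. Constants $C$ may depend on $\tau$, but not on $t$ or on the parameter $\eps$ below. When $i$ and $j$ occur together, $\{i,j\}=\{1,2\}$.

For $\eps\in(0,1)$ and $t\in I$ consider the equation
\begin{equation}\label{eq:eta}
\Delta\eta=\eps(W_1-W_2)\quad\text{on }\T,
\end{equation}
where
\[
\eta_1=\eta,\qquad\eta_2=t-\eta,\qquad\gamma_i=u_i-\eta_i,\qquad W_i=e^{-\gamma_i/\eps}.
\]
Note that $\gamma_1+\gamma_2=s-t$. The right side of (\ref{eq:eta}) is strictly increasing in $\eta$, and the constants $-1$ and $1$ are a subsolution and a supersolution. Hence there is a unique solution, and $|\eta|\le1$. Let
\[
W=W_1+W_2,\qquad L=-\Delta+W,\qquad G=L^{-1}.
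\]
The operator $G$ is symmetric and positivity preserving, and $GW=1$. Since $L$ is the linearized operator, $\eta$ is smooth in $(x,t)$ by the implicit function theorem.

For a pair of functions $(\Psi_1,\Psi_2)$ we write
\[
\av{\Psi_i}=G(W_1\Psi_1+W_2\Psi_2).
\]
At each point this is an average of values of $\Psi_1$ and $\Psi_2$ with respect to a probability measure. Define
\[
\theta_i=GW_i,\qquad w=\theta_1\theta_2,\qquad c=\theta_1-\theta_2,\qquad p=G2,\qquad q=-\partial_tp.
\]
Then $\theta_i>0$, $\theta_1+\theta_2=1$ and $p>0$. Moreover, for every smooth $F$,
\begin{equation}\label{eq:dual}
\int pLF=2\int F,\qquad\text{and in particular}\quad\int pW=2|\T|.
\end{equation}
Differentiating (\ref{eq:eta}) gives $L\partial_t\eta=W_2$ and
\begin{equation}\label{eq:gradeta}
L\nabla\eta=W_1\nabla u_1-W_2\nabla u_2.
\end{equation}
Consequently $|\nabla\eta|\le C_0$, and
\begin{equation}\label{eq:deriv}
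\partial_t\eta_i=\theta_j=-\partial_t\gamma_i,\qquad\eps\,\partial_tW_i=\theta_jW_i,\qquad\eps\nabla W_i=-W_i\nabla\gamma_i.
\end{equation}
Differentiating $Lp=2$ gives
\begin{equation}\label{eq:pq}
Lq=p\,\partial_tW>0,\qquad L\nabla p=-p\nabla W.
\end{equation}
In particular $q>0$. Finally, let
\[
v=\av{|\nabla u_i|^2}-|\nabla\eta|^2.
\]
Since $L|\nabla\eta|^2=2\nabla\eta\cdot L\nabla\eta-W|\nabla\eta|^2-2|\nabla^2\eta|^2$, (\ref{eq:gradeta}) yields
\begin{equation}\label{eq:Lv}
Lv=W_1|\nabla\gamma_1|^2+W_2|\nabla\gamma_2|^2+2|\nabla^2\eta|^2.
\end{equation}
Hence $0\le v\le C_0$.

The functions $\eta$ are uniformly Lipschitz on $\T\times I$. We fix a sequence $\eps\to0$ along which $\eta$ converges uniformly to a function $\bar\eta$, and all limits in $\eps$ are taken along this sequence. Let $\bar\eta_i$ and $\bar\gamma_i$ be the limits of $\eta_i$ and $\gamma_i$. Define the following subsets of $\T\times I$:
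\[
\Omega=\{\bar\gamma_1>0,\ \bar\gamma_2>0\},\qquad K_i=\{\bar\gamma_i=0,\ s\ge t\},\qquad Z=\{s<t\}.
\]

\begin{lem}\label{lem:limit}
The following hold.
\begin{enumerate}
\item $\bar\eta_i(\cdot,t)$ is superharmonic where $\bar\gamma_i>0$ and subharmonic where $\bar\gamma_j>0$.
\item $\bar\gamma_1,\bar\gamma_2\ge0$ on $\{s\ge t\}$. Thus $\T\times I=\Omega\cup K_1\cup K_2\cup Z$.
\item $0\le\bar\eta_i\le t$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\Delta\eta_i=\eps(W_i-W_j)$, and $W_i\to0$ locally uniformly where $\bar\gamma_i>0$. This gives (1).

Suppose that at some point
\begin{equation}\label{eq:excluded}
\bar\gamma_i<\min\{0,\bar\gamma_j\}.
\end{equation}
Then $\Delta\eta_i=\eps W_i(1-W_j/W_i)\to+\infty$ uniformly on a small disc. This is impossible because $\eta_i$ is bounded. So (\ref{eq:excluded}) never holds, and (2) follows from $\bar\gamma_1+\bar\gamma_2=s-t$.

Suppose that $\bar\eta_i(\cdot,t)$ has a negative minimum. Near any minimum point $\bar\gamma_i>0$, so by (1) and the strong minimum principle $\bar\eta_i(\cdot,t)$ is a negative constant. Then $\bar\gamma_i>0$ on $\T$. At a point where $s<t$ we get $\bar\gamma_j<0<\bar\gamma_i$, which was just excluded. Hence $\bar\eta_1,\bar\eta_2\ge0$, and their sum is $t$.
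\end{proof}

The next lemma replaces the missing cooperativity of (\ref{eq:system}).

\begin{lem}\label{lem:contact}
If $(x,t)\in K_i$ and $s(x)>t$, then $u_i(x)\ge\mu s(x)$.
\end{lem}

\begin{proof}
Suppose not. Since $\bar\gamma_j(x,t)=s(x)-t>0$, on a small disc centered at $x$ we have $s>t$, $\bar\gamma_j>0$ and $u_i<\mu s$. On this disc $\bar\eta_i$ is subharmonic, and $\Delta u_i\le\rho(u_i-\mu s)\le0$ by (\ref{eq:ui}). Thus $\bar\gamma_i$ is nonnegative and superharmonic, and it vanishes at the center. So it vanishes on the disc. Then $u_i=\bar\eta_i$ is subharmonic there, which forces $\rho\equiv0$ on the disc. This contradicts Lemma \ref{lem:analytic}.
\end{proof}

\begin{rem}
Formally, as $\eps\to0$, the function $p(\cdot,t)$ becomes the torsion function of the slice of $\Omega$ at height $t$, and $\av{\Psi_i}$ becomes the harmonic function on that slice with boundary values $\Psi_i$ on $K_i$. We do not use these limits.
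\end{rem}

\section{Local estimates}\label{sec:local}

We first show that $\av{\,\cdot\,}$ is almost a local operation where $p$ is small.

\begin{lem}\label{lem:local}
We have $p\le C_0R^2$. If $\Psi_1,\Psi_2$ are $\Lambda$-Lipschitz on $\T$, then
\begin{equation}\label{eq:local}
|\av{\Psi_i}-\theta_1\Psi_1-\theta_2\Psi_2|\le\Lambda\sqrt{2p}.
\end{equation}
In particular,
\begin{equation}\label{eq:aligned}
|\nabla\gamma_i-\theta_j\nabla s|+\big|v-w|\nabla s|^2\big|+\big|\nabla\gamma_1\cdot\nabla\gamma_2-w|\nabla s|^2\big|\le C_0\sqrt p.
\end{equation}
\end{lem}

\begin{proof}
Let $\psi=R^2\psi_0(x/R)$, where $\psi_0\ge0$ is smooth, is supported in $\{|x|<2\}$, and equals $1-|x|^2/2$ for $|x|\le1$. Outside $\{|x|<R\}$ we have $\gamma_1+\gamma_2<0$, so $W\ge1$ there. Hence $L(\psi+\|\Delta\psi_0\|_\infty+2)\ge2$ on $\T$, and the bound on $p$ follows.

Fix $x\in\T$ and let $d$ be the distance to $x$. On a flat torus $\Delta d^2\le4$ in the sense of distributions, so $L(d^2+2p)\ge Wd^2$. Therefore $G(Wd^2)(x)\le2p(x)$. Since $GW=1$, the Cauchy-Schwarz inequality gives $G(Wd)(x)\le\sqrt{2p(x)}$. The left side of (\ref{eq:local}) at $x$ is at most $\Lambda G(Wd)(x)$, which proves (\ref{eq:local}).

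By (\ref{eq:gradeta}) and (\ref{eq:local}), $\nabla\eta$ differs from $\theta_1\nabla u_1-\theta_2\nabla u_2$ by at most $C_0\sqrt p$. This bounds the first and third terms in (\ref{eq:aligned}). For the second term we also use
\[
\theta_1|\nabla u_1|^2+\theta_2|\nabla u_2|^2-|\theta_1\nabla u_1-\theta_2\nabla u_2|^2=w|\nabla s|^2.\qedhere
\]
\end{proof}

Next we define a substitute for the characteristic function of $\Omega$. Fix a smooth nonincreasing function $\chi_0$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Put
\[
\delta=\eps^{1/5},\qquad\chi=\chi(p)=\chi_0\Big(\frac{\log p}{\log\delta}\Big).
\]
Thus $\chi=0$ where $p\le\delta^2$, $\chi=1$ where $p\ge\delta$, and $0\le\chi'(p)\le C/(p|\log\delta|)$. Since $\partial_t\chi=-q\chi'(p)$,
\begin{equation}\label{eq:dtchi}
\partial_t\chi\le0,\qquad\int_I|\partial_t\chi|\,dt\le1.
\end{equation}

\begin{lem}\label{lem:cutoff}
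As $\eps\to0$, the following hold.
\begin{enumerate}
\item $\int\chi|\Delta\eta|+\int\sqrt p\,|\nabla\chi|\to0$, uniformly in $t$.
\item $\int_{\{s<t\}}(p+\chi)\to0$ for every $t\in I$.
\item Let $S\subset\Omega$ be compact and $0<r\le1$. Suppose that $(x',t)\in\Omega$ whenever $(x,t)\in S$ and $|x'-x|\le r$. Then $p\ge r^2/4$ and $\chi=1$ on $S$ for small $\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $\chi\le p/\delta^2$ and $|\Delta\eta|\le\eps W$, the first integral is at most $2|\T|\eps/\delta^2$ by (\ref{eq:dual}). Testing $Lp=2$ with $\min\{\log_+(p/\delta^2),|\log\delta|\}$ gives
\[
\int_{\{\delta^2<p<\delta\}}\frac{|\nabla p|^2}p\le2|\T||\log\delta|.
\]
By the Cauchy-Schwarz inequality, the second integral is at most $C|\log\delta|^{-1/2}$.

(2) Let $\sigma>0$. On $\{s\le t-\sigma\}$ we have $W\ge e^{\sigma/(2\eps)}$. By (\ref{eq:dual}), the integral of $p+\chi$ over this set is at most $C\delta^{-2}e^{-\sigma/(2\eps)}$, which tends to $0$. Since $p+\chi\le C$, we conclude by letting $\sigma\to0$.

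(3) For small $\eps$ we have $W\le1$ on all the discs in question. On such a disc $L\big(\frac14(r^2-|x'-x|^2)\big)\le2$, and the maximum principle gives $p(x,t)\ge r^2/4$.
\end{proof}

The last lemma of this section says that the two measures which appear in the derivative of the mass concentrate on the contact sets.

\begin{lem}\label{lem:conc}
Let $\Psi_0,\Psi_1,\Psi_2$ be continuous on $\T\times I$ and independent of $\eps$. Assume that $\Psi_i\le0$ on $K_i$ for $i=1,2$, and that $\Psi_0\le0$ on $K_1\cup K_2$. Then, as $\eps\to0$,
\[
\int_I\int\chi\av{\Psi_i}_+\,dt\to0,\qquad\int_I\int|\partial_t\chi|(\Psi_0)_+\,dt\to0.
\]
\end{lem}

\begin{proof}
Let $\sigma>0$ and $z=(t-s)_+^2$. By Lemma \ref{lem:limit}(2), the zero set of $(\bar\gamma_i)_++z$ is $K_i$. By compactness, there is $C_\sigma$ with
\[
\Psi_i\le\sigma+C_\sigma\big((\bar\gamma_i)_++z\big).
\]
Since $W_i(\gamma_i)_+\le\eps$, we have
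\begin{equation}\label{eq:gap}
\av{(\bar\gamma_i)_+}\le\eps p+\|\eta-\bar\eta\|_\infty\to0\quad\text{uniformly.}
\end{equation}
Also $z(\cdot,t)\in W^{2,\infty}(\T)$, the function $\Delta z$ vanishes a.e.\ outside $\{s<t\}$, and $G(Wz)=z+G\Delta z$. Hence
\[
\int\chi\,G(Wz)\le\int\chi z+\frac12\int p|\Delta z|\le C\int_{\{s<t\}}(\chi+p).
\]
The first claim follows from Lemma \ref{lem:cutoff}(2) and dominated convergence, because $\sigma$ is arbitrary.

The compact set $\{\Psi_0\ge\sigma\}$ lies in $\Omega\cup Z$. Cover it by finitely many closed boxes $U\times[t_1,t_2]$, each contained in $\Omega$ or in $Z$. The integral of $|\partial_t\chi|$ over such a box is $\int_U(\chi(\cdot,t_1)-\chi(\cdot,t_2))$, which tends to $0$ by Lemma \ref{lem:cutoff}(2) and (3). By (\ref{eq:dtchi}), the rest of $\T\times I$ contributes at most $\sigma|\T|$. This proves the second claim.
\end{proof}

\section{Mass monotonicity formula}\label{sec:mass}

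In this section, $o(1)$ denotes a function of $t$ that tends to zero in the sense of distributions on $(\tau,1-\tau)$ as $\eps\to0$. Such terms may be differentiated, and multiplied by fixed smooth functions of $t$. Let
\[
Y=\frac{\nabla p}q.
\]
We estimate $\int wq|\nabla Y|^2$ from above and from below.

\begin{lem}\label{lem:upper}
For every $\eps$ and $t$,
\[
\int wq|\nabla Y|^2\le-\frac d{dt}\int v+\int\big(\av{\Delta u_i}-c\Delta\eta\big).
\]
\end{lem}

\begin{proof}
We have $\Delta(q|Y|^2)=2q|\nabla Y|^2+2Y\cdot\Delta\nabla p-|Y|^2\Delta q$. By (\ref{eq:pq}),
\[
-L(q|Y|^2)=2q|\nabla Y|^2+p\big(2Y\cdot\nabla W+|Y|^2\partial_tW\big).
\]
From $L\theta_i=W_i$ and $\theta_1+\theta_2=1$ we get
\begin{equation}\label{eq:Lw}
Lw=W_1\theta_2^2+W_2\theta_1^2+2|\nabla\theta_2|^2.
\end{equation}
Multiply the first identity by $w$ and integrate. By the symmetry of $L$ and (\ref{eq:deriv}),
\begin{align*}
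2\int wq|\nabla Y|^2={}&\sum_{i=1}^2\int W_i\Big(\frac{p\theta_i}\eps\big(2\theta_jY\cdot\nabla\gamma_i-\theta_j^2|Y|^2\big)-q\theta_j^2|Y|^2\Big)\\
&-2\int q|Y|^2|\nabla\theta_2|^2.
\end{align*}
We apply $|\theta_jY-\nabla\gamma_i|^2\ge0$ to both terms in the sum, and $|Y\otimes\nabla\theta_2+\nabla^2\eta|^2\ge0$ to the last term. This gives
\begin{equation}\label{eq:S}
2\int wq|\nabla Y|^2\le\int(S_1+S_2)+\int\big(2q|\nabla^2\eta|^2+4\nabla^2\eta(\nabla p,\nabla\theta_2)\big),
\end{equation}
where
\[
S_i=W_i\Big(\frac{p\theta_i}\eps|\nabla\gamma_i|^2+q|\nabla\gamma_i|^2-2\theta_j\nabla p\cdot\nabla\gamma_i\Big).
\]

It remains to compute the right side of (\ref{eq:S}). By (\ref{eq:deriv}),
\[
S_i=-\partial_t\big(pW_i|\nabla\gamma_i|^2\big)+\frac p\eps W_i|\nabla\gamma_i|^2+2\eps\nabla W_i\cdot\nabla(\theta_jp).
\]
Since $\eps^{-1}W_i|\nabla\gamma_i|^2=\eps\Delta W_i+W_i\Delta\gamma_i$, integration by parts gives
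\[
\int S_i=-\frac d{dt}\int pW_i|\nabla\gamma_i|^2+\int\big(pW_i\Delta\gamma_i+(\theta_i-\theta_j)p\,\eps\Delta W_i\big).
\]
Add these two identities, and use $\eps(W_1-W_2)=\Delta\eta$, $W_1-W_2=Lc$ and (\ref{eq:dual}):
\[
\int(S_1+S_2)=-\frac d{dt}\sum_{i=1}^2\int pW_i|\nabla\gamma_i|^2+2\int\av{\Delta u_i}+\int\Delta\eta\,\big(\Delta(cp)-pLc\big).
\]
As $Lp=2$ and $\nabla c=-2\nabla\theta_2$, we have
\[
\Delta(cp)-pLc=-2c-4\dv(p\nabla\theta_2).
\]
Two integrations by parts and $\theta_2=\partial_t\eta$ give
\[
\int\Delta\eta\,\dv(p\nabla\theta_2)=\int\Big(\nabla^2\eta(\nabla p,\nabla\theta_2)+\frac p2\,\partial_t|\nabla^2\eta|^2\Big).
\]
When we insert these formulas in (\ref{eq:S}), the terms $\nabla^2\eta(\nabla p,\nabla\theta_2)$ cancel. Since $q=-\partial_tp$, the right side of (\ref{eq:S}) equals
\[
-\frac d{dt}\int p\Big(\sum_{i=1}^2W_i|\nabla\gamma_i|^2+2|\nabla^2\eta|^2\Big)+2\int\big(\av{\Delta u_i}-c\Delta\eta\big).
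\]
By (\ref{eq:Lv}) and (\ref{eq:dual}), the first integral is $2\int v$.
\end{proof}

\begin{lem}\label{lem:lower}
For every $\eps$ and $t$,
\[
\int wq|\nabla Y|^2\ge\int w\chi'(p)\frac{|\nabla p|^2}q-C\delta.
\]
\end{lem}

\begin{proof}
In two dimensions, $q|\nabla Y+q^{-1}\mathrm{Id}|^2\ge0$ reads $q|\nabla Y|^2\ge-2\dv Y-2/q$. We multiply this by $\chi w$, and recall that $0\le\chi\le1$. Let $X=\int_0^p\chi(p')\,dp'$, so that $\nabla X=\chi\nabla p$ and $0\le X\le p\chi$. Integrating by parts, and writing $2=Lp$ in the second line, we find
\begin{align*}
-2\int\chi w\dv Y&=\int\Big(2w\chi'\frac{|\nabla p|^2}q+\frac2q\nabla X\cdot\nabla w\Big),\\
2\int\frac{\chi w}q&=\int\Big(w\chi'\frac{|\nabla p|^2}q+\nabla X\cdot\nabla\frac wq+\frac{\chi wWp}q\Big).
\end{align*}
Subtracting and integrating by parts once more,
\[
\int wq|\nabla Y|^2\ge\int w\chi'\frac{|\nabla p|^2}q+\int X\Big(w\Delta\frac1q-\frac{\Delta w}q\Big)-\int\frac{\chi wWp}q.
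\]
By (\ref{eq:pq}) and (\ref{eq:Lw}), $\Delta q\le Wq$ and $\Delta w\le Ww$. The former implies $\Delta(1/q)\ge-W/q$. So the last two integrals together are at least $-3\int\chi wWp/q$.

Now $wW\le\theta_2W_1+\theta_1W_2=\eps\,\partial_tW$, so $wWp\le\eps Lq$. Also $\chi\le p^2/\delta^4$ and $\eps=\delta^5$. Using $\nabla(p^2/q)\cdot\nabla q\le|\nabla p|^2$, we obtain
\[
\int\frac{\chi wWp}q\le\delta\int\frac{p^2}qLq\le\delta\int\big(|\nabla p|^2+Wp^2\big)=2\delta\int p\le C\delta.\qedhere
\]
\end{proof}

The two lemmas combine into the following inequality. Its proof does not use the equations (\ref{eq:ui}).

\begin{prop}\label{prop:key}
We have
\[
\frac d{dt}\int\chi v\le\int\chi\av{\Delta u_i}+o(1).
\]
\end{prop}

\begin{proof}
Since $|\nabla p-q\nabla s|^2\ge0$,
\[
w\chi'\frac{|\nabla p|^2}q\ge2w\nabla s\cdot\nabla\chi+w|\nabla s|^2\partial_t\chi.
\]
Let $\Xi=\theta_1\nabla\gamma_1+\theta_2\nabla\gamma_2$ and $\Gamma=\nabla\gamma_1\cdot\nabla\gamma_2$. By (\ref{eq:aligned}), we may replace $2w\nabla s$ by $\Xi$, and $w|\nabla s|^2$ by $\Gamma$, with an error of at most $C_0\sqrt p\,(|\nabla\chi|+|\partial_t\chi|)$. This error tends to $0$ in $L^1(\T\times I)$, by Lemma \ref{lem:cutoff}(1), by (\ref{eq:dtchi}), and because $p\le\delta$ wherever $\partial_t\chi\ne0$. Thus Lemma \ref{lem:lower} gives
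\[
\int wq|\nabla Y|^2\ge\int\big(\Xi\cdot\nabla\chi+\Gamma\partial_t\chi\big)+o(1).
\]
By (\ref{eq:deriv}),
\[
\dv\Xi+\partial_t\Gamma=\theta_1\Delta\gamma_1+\theta_2\Delta\gamma_2=\theta_1\Delta u_1+\theta_2\Delta u_2-c\Delta\eta.
\]
Therefore
\[
\int\big(\Xi\cdot\nabla\chi+\Gamma\partial_t\chi\big)=-\frac d{dt}\int(1-\chi)\Gamma+\int(1-\chi)\big(\theta_1\Delta u_1+\theta_2\Delta u_2-c\Delta\eta\big).
\]
Where $\chi\ne1$ we have $p\le\delta$. There, by Lemma \ref{lem:local}, both $\Gamma-v$ and $\theta_1\Delta u_1+\theta_2\Delta u_2-\av{\Delta u_i}$ are bounded by $C_0\sqrt\delta$. Hence
\[
\int wq|\nabla Y|^2\ge-\frac d{dt}\int(1-\chi)v+\int(1-\chi)\big(\av{\Delta u_i}-c\Delta\eta\big)+o(1).
\]
Comparing with Lemma \ref{lem:upper}, we get
\[
\frac d{dt}\int\chi v\le\int\chi\big(\av{\Delta u_i}-c\Delta\eta\big)+o(1).
\]
The term containing $\Delta\eta$ tends to zero by Lemma \ref{lem:cutoff}(1).
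\end{proof}

We need one more identity, for the lower order terms.

\begin{lem}\label{lem:potential}
We have
\[
\int\chi\,\partial_t\big(\Pi(\eta_1,\eta_2)\big)=\int\chi\av{\eta_i-\mu t}+\int p\,\partial_t|\nabla\eta|^2+o(1).
\]
\end{lem}

\begin{proof}
By (\ref{eq:deriv}), $\partial_t(\Pi(\eta_1,\eta_2))=y-\mu t$, where $y=\theta_1\eta_1+\theta_2\eta_2$. Since $L\theta_i=W_i$ and $\nabla\theta_2=-\nabla\theta_1=\partial_t\nabla\eta$,
\[
L\big(y-\av{\eta_i}\big)=2\partial_t|\nabla\eta|^2-c\Delta\eta.
\]
By (\ref{eq:dual}),
\[
\int\big(y-\av{\eta_i}\big)=\int p\,\partial_t|\nabla\eta|^2-\frac12\int pc\Delta\eta,
\]
and $\int p|\Delta\eta|\le\eps\int pW=2\eps|\T|$. Finally, $(1-\chi)|y-\av{\eta_i}|\le C_0\sqrt\delta$ by (\ref{eq:local}).
\end{proof}

We can now define the mass:
\begin{equation}\label{eq:mass}
M(t)=\int\chi\Big(\frac v{1-t}+\Pi(u_1,u_2)-\Pi(\eta_1,\eta_2)\Big)+\int p|\nabla\eta|^2.
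\end{equation}
It is smooth in $t$, and $|M|\le C$ on $I$.

\begin{thm}\label{thm:mass}
As $\eps\to0$,
\[
M'(t)\le-\int q|\nabla\eta|^2+o(1).
\]
\end{thm}

\begin{proof}
Let $\kappa=1/(1-t)$, so that $\kappa'=\kappa^2$. Differentiate (\ref{eq:mass}), and apply Proposition \ref{prop:key}, Lemma \ref{lem:potential} and $v\le\av{|\nabla u_i|^2}$. By uniform convergence and (\ref{eq:dtchi}), we may replace the undifferentiated $\eta_i$ by $\bar\eta_i$. The result is
\[
M'+\int q|\nabla\eta|^2\le\int\chi\av{\Psi_i}+\int|\partial_t\chi|\Psi_0+o(1),
\]
where
\[
\Psi_i=\kappa\Delta u_i+\kappa^2|\nabla u_i|^2-\bar\eta_i+\mu t,\qquad\Psi_0=\Pi(\bar\eta_1,\bar\eta_2)-\Pi(u_1,u_2).
\]
On $K_i$ we have $\bar\eta_i=u_i$ and $\bar\eta_j=u_j-(s-t)$, and (\ref{eq:ui}) holds. Using $\kappa\rho-1=-\kappa(s-t)$, we find that on $K_i$
\begin{align*}
\Psi_i&=-(s-t)\big(\kappa^2g_i+\kappa(u_i-\mu s)+\mu\big),\\
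\Psi_0&=-(s-t)\Big(u_i-\mu s+\frac\mu2(s-t)\Big).
\end{align*}
Both vanish if $s=t$. If $s>t$, both are nonpositive by Lemma \ref{lem:contact}, since $\mu>0$. Lemma \ref{lem:conc} completes the proof.
\end{proof}

\section{Asymptotic behavior}\label{sec:asymp}

In this section we estimate the mass near $t=0$, which corresponds to spatial infinity, and near $t=1$, which corresponds to the zeros of $\phi$.

\begin{lem}\label{lem:ends}
There is a function $\omega(\tau)$, tending to $0$ as $\tau\to0$, such that
\begin{align*}
\limsup_{\eps\to0}M(t)&\le\omega(\tau)&&\text{for }t\in[\tau,2\tau],\\
\liminf_{\eps\to0}M(t)&\ge-\omega(\tau)&&\text{for }t\in[1-2\tau,1-\tau].
\end{align*}
\end{lem}

\begin{proof}
Let $t\le2\tau$. Since $u_i\ge0$ and $|\nabla^2u_i|\le C_0$, Taylor's formula gives $|\nabla u_i|^2\le C_0u_i$. By Lemma \ref{lem:limit}(3), $u_i\le(\bar\gamma_i)_++t$. So (\ref{eq:gap}) shows that, for small $\eps$,
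\[
v+|\nabla\eta|^2=\av{|\nabla u_i|^2}\le C_0\tau.
\]
Lemma \ref{lem:limit}(3) also gives $-\Pi(\bar\eta_1,\bar\eta_2)\le\mu t^2/2\le\tau$. Next, let
\[
U_\tau=\{u_1>2\tau,\ u_2>2\tau\}.
\]
This set lies in $\{|x|<R\}$ and is the same for the original functions on $\R^2$. By Lemma \ref{lem:limit}(3),
\begin{equation}\label{eq:Utau}
U_\tau\times[\tau,2\tau]\subset\Omega.
\end{equation}
Thus $\chi\to1$ on $U_\tau$ by Lemma \ref{lem:cutoff}(3). Outside $U_\tau$ we have $\Pi(u_1,u_2)\le u_1u_2\le2\tau$. Since $p\le C_0R^2$ and $|\T|=36R^2$, we conclude that
\[
\limsup_{\eps\to0}M(t)\le\int_{U_\tau}\Pi(u_1,u_2)+C_0\tau R^4.
\]
As $\tau\to0$, we have $\tau R^4\to0$. The sets $U_\tau$ increase to $\R^2$ by Lemma \ref{lem:system}, so the integral tends to $0$ by (\ref{eq:poho}).

Now let $t\ge1-2\tau$. Since $v\ge0$, we have $M(t)\ge-C_0\int\chi$. By Lemma \ref{lem:cutoff}(2),
\[
\limsup_{\eps\to0}\int\chi\le|\{s\ge1-2\tau\}|.
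\]
As $\tau\to0$, the right side tends to $|\{\phi=0\}|=0$.
\end{proof}

\begin{cor}\label{cor:diss}
We have
\[
\limsup_{\eps\to0}\int_{2\tau}^{1-2\tau}\int q|\nabla\eta|^2\,dt\le2\omega(\tau).
\]
\end{cor}

\begin{proof}
Take $\zeta\in C_c^\infty(\tau,1-\tau)$ that equals $1$ on $[2\tau,1-2\tau]$ and is monotone on each of the two remaining intervals. By Theorem \ref{thm:mass}, the left side is at most $\limsup_{\eps\to0}\int_I\zeta'M\,dt$. Since $M$ is bounded, the claim follows from Lemma \ref{lem:ends} and Fatou's lemma.
\end{proof}

\section{Proof of main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:parallel}]
The statement is trivial for the vacuum. Otherwise, define a continuous function on $\R^2$ by
\[
\beta=\min_{\theta\in[0,1]}|\nabla u_1-\theta\nabla s|.
\]
Since $\nabla u_1=\nabla\eta+\nabla\gamma_1$, (\ref{eq:aligned}) gives
\begin{equation}\label{eq:beta}
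\beta\le|\nabla\eta|+C_0\sqrt p\quad\text{for }|x|<R,
\end{equation}
with $C_0$ independent of $\tau$, $\eps$ and $t$.

Suppose that $\beta\not\equiv0$. By Lemma \ref{lem:analytic} there is a closed disc $U$ on which $\beta>0$ and $s<1$. Choose $b\in(0,\frac14]$ with $\beta\ge(1+C_0)\sqrt b$ on $U$. By (\ref{eq:beta}), $|\nabla\eta|^2\ge b$ at all points of $U$ where $p\le b$. As $q=-\partial_tp>0$, for $x\in U$ we get
\[
\int_{2\tau}^{1-2\tau}q|\nabla\eta|^2\,dt\ge b\big(\min\{p(x,2\tau),b\}-p(x,1-2\tau)\big).
\]
Here we take $\tau$ so small that $s<1-2\tau$ on $U$, and that the closed unit neighborhood of $U$ lies in $U_\tau$. By (\ref{eq:Utau}) and Lemma \ref{lem:cutoff}(3), $p(\cdot,2\tau)\ge\frac14$ on $U$ for small $\eps$. By Lemma \ref{lem:cutoff}(2), $p(\cdot,1-2\tau)\to0$ in $L^1(U)$. Corollary \ref{cor:diss} now gives
\[
b^2|U|\le2\omega(\tau).
\]
Letting $\tau\to0$, we reach a contradiction.
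\end{proof}

We return to the original functions on $\R^2$.

\begin{prop}\label{prop:radial}
The functions $s$ and $B$ are radially symmetric about a common point.
\end{prop}

\begin{proof}
Since $s$ is not constant, there is a point where $\nabla s\ne0$. At this point $0<s<1$. By Theorem \ref{thm:parallel}, nearby we have $B=h(s)$ for a smooth function $h$. The sum and the difference of the equations (\ref{eq:system}) are
\begin{equation}\label{eq:sB}
\Delta s=-\frac{|\nabla s|^2+4|\nabla B|^2}{2\rho}+\lambda\rho s,\qquad\Delta B=-\frac{\nabla s\cdot\nabla B}\rho+\rho B.
\end{equation}
Substituting $B=h(s)$ and eliminating $\Delta s$, we find
\begin{equation}\label{eq:h}
\Big[(1-s)h''+\frac12h'-2(h')^3\Big]|\nabla s|^2=(1-s)^2(h-\lambda sh').
\end{equation}

Suppose that the bracket vanishes on an interval. Then $h=h_0s^m$ there, with $h_0$ constant and $m=1/\lambda>1$. The bracket becomes a linear combination of $s^{m-2}$, $s^{m-1}$ and $s^{3m-3}$. The first exponent is smaller than the other two, and its coefficient is $h_0m(m-1)$. Hence $h_0=0$, and $B\equiv0$ by analyticity. By (\ref{eq:poho}), $s\equiv0$, which was excluded.

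So the bracket does not vanish on some smaller disc. There, by (\ref{eq:h}) and (\ref{eq:sB}), both $|\nabla s|$ and $\Delta s$ are functions of $s$. We finish with the classical argument for isoparametric functions. A suitable function $\ell$ of $s$ satisfies $|\nabla\ell|=1$ and $\Delta\ell=k(\ell)$. In two dimensions this implies
\[
\nabla^2\ell=k(\mathrm{Id}-\nabla\ell\otimes\nabla\ell),
\]
and $\Delta|\nabla\ell|^2=0$ gives $k'=-k^2$. If $k\equiv0$, then $\nabla\ell$ is constant. By analyticity $s$ is invariant under translations in one direction, which contradicts its decay. Otherwise $k$ does not vanish and $x-\nabla\ell/k$ is a constant $x_0$. The angular derivatives of $s$ and $B$ about $x_0$ then vanish on the disc, and hence on $\R^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume that the solution is not the vacuum, and move the center given by Proposition \ref{prop:radial} to the origin. Let $\alpha(r)=\int_0^rB(r')r'\,dr'$. The vector field $\alpha\nabla\vartheta$ is smooth and divergence free, and its curl is $B$. After a gauge transformation, $A=\alpha\nabla\vartheta$, and then $\phi$ is analytic.

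The second equation of (\ref{eq:GL}) reads $\im(\bar\phi D\phi)=-rB'\nabla\vartheta$. For large $r$ we have $\phi\ne0$, and so
\[
\nabla\arg\phi=\Big(\alpha-\frac{rB'}\rho\Big)\nabla\vartheta.
\]
The left side is curl free, so the radial coefficient on the right is a constant. This constant is the degree $N$. Since $|B'|\le|D\phi|$ decays exponentially, $\alpha(\infty)=N$. After multiplying $\phi$ by a constant phase, $\phi e^{-iN\vartheta}$ is positive and radial for large $r$. By analyticity, $\phi=f(r)e^{iN\vartheta}$ for all $r>0$, with $f$ real and $f(\infty)=1$.

The second equation of (\ref{eq:GL}) now becomes
\[
\alpha''-\frac{\alpha'}r=f^2(\alpha-N),\qquad\alpha(0)=0,\quad\alpha(\infty)=N.
\]
If $N=0$, the maximum principle gives $\alpha\equiv0$. Then $B\equiv0$, and $s\equiv0$ by (\ref{eq:poho}), a contradiction. So $N\ne0$, and $f(0)=0$ because $\phi$ is continuous. With $a=\alpha/N$, the solution has the form (\ref{eq:ansatz}), and (\ref{eq:GL}) reduces to (\ref{eq:ode}).
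\end{proof}

\section{Radial solutions}\label{sec:radial}

We have not assumed that $f$ has a sign. In this section we show that Theorem \ref{thm:parallel} also excludes nodal profiles. The same conclusion follows from \cite{Mu1} by a different argument.

\begin{thm}
Let $0<\lambda<1$. For every finite energy symmetric vortex, $f'>0$ and $a'>0$ on $(0,\infty)$.
\end{thm}

\begin{proof}
We may assume that $N>0$. Let $V=N(1-a)/r$, so that $B'=-f^2V$ and $V'=-B-V/r$. By Theorem \ref{thm:parallel}, $|B'|\le|ff'|$, and hence
\begin{equation}\label{eq:fV}
|fV|\le|f'|.
\end{equation}
(For the profiles that minimize the radial energy, this inequality is due to Gustafson-Sigal \cite{GS}.) Put
\[
T=(f')^2-f^2V^2+B^2-\frac\lambda4s^2.
\]
By (\ref{eq:ode}) and (\ref{eq:fV}), $T'=-\frac2r\big((f')^2-f^2V^2\big)\le0$. Since $T(\infty)=0$, we have $T\ge0$.

Suppose that $f'(r_0)=0$ for some $r_0>0$. Then $f(r_0)\ne0$, by uniqueness for the equation of $f$. By (\ref{eq:fV}), $V(r_0)=0$ and $|fV'|\le|f''|$ at $r_0$. The last inequality says that $|B|\le\lambda s/2$ at $r_0$. Thus
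\[
T(r_0)\le-\frac{\lambda(1-\lambda)}4s(r_0)^2<0,
\]
a contradiction. So $f'$ does not vanish, and $f'>0$ by the boundary conditions. The maximum principle gives $1-a>0$. Hence $B$ decreases strictly to $0$, and $a'=rB/N>0$.
\end{proof}

\begin{rem}\label{rem:coop}
The derivative of the right side of (\ref{eq:system}) for $u_1$ with respect to $u_2$ is $|\nabla u_1|^2/\rho^2+u_1+\mu(1-2s)$. At the center of a symmetric vortex with $N>0$, it tends to $\frac\lambda2-B(0)$. Letting $r\to0$ in $T\ge0$ gives $B(0)\ge\sqrt\lambda/2>\lambda/2$. So the system fails to be cooperative near the center, for every $\lambda\in(0,1)$.
\end{rem}

\appendix

\section{Pohozaev identity}

The following identity is classical \cite{JT}. We include the short proof.

\begin{thm}\label{thm:poho}
Every finite energy solution of (\ref{eq:GL}) satisfies
\[
\int_{\R^2}B^2\,dx=\frac\lambda4\int_{\R^2}(1-|\phi|^2)^2\,dx.
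\]
\end{thm}

\begin{proof}
For $k,l\in\{1,2\}$ let
\[
T_{kl}=\re(\overline{D_k\phi}\,D_l\phi)+\frac12\Big(B^2-|D\phi|^2-\frac\lambda4s^2\Big)\delta_{kl}.
\]
The first equation of (\ref{eq:GL}) gives
\[
\sum_k\re(\overline{D_k^2\phi}\,D_l\phi)=\frac\lambda8\partial_l(s^2).
\]
The second equation, together with $[D_1,D_2]=-iB$, gives
\[
\sum_k\re(\overline{D_k\phi}\,D_kD_l\phi)=\frac12\partial_l\big(|D\phi|^2-B^2\big).
\]
Hence $\sum_k\partial_kT_{kl}=0$, and
\[
\sum_{k,l}\partial_k(x_lT_{kl})=T_{11}+T_{22}=B^2-\frac\lambda4s^2.
\]
Integrate over large discs. The boundary terms tend to zero by Theorem \ref{thm:JT}.
\end{proof}

\end{document}
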